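\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\eps}{\varepsilon}

\title{Flow-Cut Gaps for Symmetric Demands\\ in Directed Polymatroidal Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study multicommodity flows and cuts with $k$ symmetric demands in directed
polymatroidal networks. Chekuri, Kannan, Raja and Viswanath \cite{CKRV} bounded
the gap between maximum concurrent flow and sparsest cut by
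$O(\min\{\log^3 k,\log^2 n\log\log n\})$, and the best lower bound known was the
$\Omega(\log k)$ inherited from undirected graphs. We show that the worst-case
gap is
\[
O(\log k\log\log k)\qquad\text{and}\qquad
\Omega\!\left(\frac{\log k\,\log\log k}{(\log\log\log k)^2}\right).
\]
The same bounds hold for throughput flow and multicut.

The lower bound is the main result, and it holds already with ordinary edge
capacities. It shows that Seymour's $O(\log n\log\log n)$ bound on the
integrality gap of feedback arc set cannot be improved to $O(\log n)$, and that
neither can the loss of directed low-diameter decompositions. The construction
combines a tree code with a high-dimensional grid of counters.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed network on $n$ nodes in which $k$ pairs
$s_1t_1,\ldots,s_kt_k$ wish to communicate. The demands are \emph{symmetric} if
each pair needs the same rate in both directions. In a \emph{standard} network
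every edge has its own capacity. In the \emph{polymatroidal} networks of Lawler
and Martel \cite{LM} and Hassin \cite{Hassin}, the edges entering a node share a
submodular capacity constraint, and so do the edges leaving it. In both models a
cut limits the achievable rates, and the flow-cut gap measures how far the best
such limit can be from the truth.

\medskip\noindent
{\bf Flow-cut gaps for symmetric demands:}
In undirected networks the gap is $\Theta(\log k)$, for standard capacities
\cite{LR,GVY,LLR,AR} and for polymatroidal ones \cite{CKRV}. In directed networks
with arbitrary demands it is polynomial in $n$; see \cite{CK,BS}. Symmetric
demands lie in between. Klein, Plotkin, Rao and Tardos \cite{KPRT} proved gaps of
$O(\log^2k)$ for multicut and $O(\log^3k)$ for sparsest cut in standard networks.
Even, Naor, Rao and Schieber \cite{ENRS} improved the first bound to
$O(\log k\log\log k)$. The usual passage from multicut to sparsest cut loses one
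more logarithm. Chekuri, Kannan, Raja and Viswanath \cite{CKRV} reduced directed
polymatroidal networks to standard ones, and so obtained a gap of
$O(\min\{\log^3k,\log^2n\log\log n\})$ for sparsest cut. These results leave open
whether the gap for symmetric demands is $O(\log k)$, as it is in undirected
networks.

\medskip\noindent
{\bf Feedback arc sets and low-diameter decompositions:}
If the demand pairs are the ends of the edges, a multicut is a feedback arc set.
Seymour \cite{Seymour} showed in 1995 that the minimum feedback arc set is within
a factor $O(\log n\log\log n)$ of the maximum fractional packing of cycles; see
also \cite{ENSS}. His argument is the source of the $\log\log$ factor above. The
same factor appears in the directed low-diameter decompositions of Bringmann,
Fischer, Haeupler and Latypov \cite{BFHL} and in Filtser's embedding of digraphs
into DAGs \cite{Filtser}. To our knowledge the best lower bound for the integrality
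gap and for the decompositions has remained $\Omega(\log n)$; see \cite{BFHL,AF}
for recent accounts.

\subsection{Overview of results and technical ideas}

We determine the gap for symmetric demands up to a factor
$O((\log\log\log k)^2)$.

\begin{itemize}
\item In every directed polymatroidal network the gap between maximum concurrent
flow and sparsest cut is $O(\log k\log\log k)$ (Theorem~\ref{thm:upper}).
\item There are standard networks in which this gap is
$\Omega(\log k\log\log k/(\log\log\log k)^2)$, and likewise for throughput flow
and multicut (Theorem~\ref{thm:lower}). So the $O(\log k)$ bound of the undirected
case is false for symmetric demands.
\item The same lower bound, with $n$ in place of $k$, holds for the integrality gap
of feedback arc set and for the loss of directed low-diameter decompositions
(Corollary~\ref{cor:fas}).
\end{itemize}

The upper bound is a short application of known tools. We run Seymour's recursion
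once over all distance scales, as in the spreading metric framework of
\cite{ENRS}, and apply the reduction of \cite{CKRV}. The embedding of
\cite{Filtser} is a closely related all-scales statement in terms of $n$.

The lower bound needs a new construction, which we describe informally. A node
consists of an element of an abelian group and about $M$ counters. The only edges
that can be cut cheaply decrease $M$ counters at once. An edge of \emph{level} $j$
adds a generator to the group element, increases each counter $q<j$ by an amount
that decays with the distance from $q$ to $j$, and resets all later counters. The
generators form a tree code in the sense of Schulman \cite{Schulman}: a cycle whose
first level is $i$ must use many edges from every interval of levels starting at
$i$. Counter $i-1$ is never reset on such a cycle, and it receives a contribution
from every distance scale. Cycles are therefore longer than in a single-scale
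construction by a factor equal to the number of scales.

The main work is to show that the costs of destroying the cycles of the different
levels add up. The resets let us put any feedback arc set into a lexicographic
form. We then show that if this form has few boundaries, some level has a setting
of the counters that avoids the boundaries for most group elements at once. This
contradicts the expansion of the generators of that level.

\section{Multicommodity Flows and Cuts with Symmetric Demands}

We follow the conventions of \cite{CKRV}. Logarithms are to base $2$. In a directed
polymatroidal network each node $v$ has monotone submodular functions $\rho_v^-$
and $\rho_v^+$, vanishing on the empty set, on its incoming edges $\delta^-(v)$ and
its outgoing edges $\delta^+(v)$.

\subsection{Flows}

A multicommodity flow is feasible if, for every $v$ and $S\subseteq\delta^\pm(v)$,
the total flow on $S$ is at most $\rho_v^\pm(S)$. Pair $i$ has rate $R_i$ if it sends
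$R_i$ units in each direction. The \emph{maximum throughput flow} is the largest
value of $2\sum_iR_i$. Given demands $D_i>0$, the \emph{maximum concurrent flow} is
the largest $\lambda$ for which the rates $R_i=\lambda D_i$ are feasible.

\subsection{Cuts}

To price a set $F\subseteq E$, assign each of its edges to one of its ends, and let
$F_v$ be the set assigned to $v$. The cost $\nu(F)$ is the minimum over assignments
of $\sum_v\bigl(\rho_v^-(F_v\cap\delta^-(v))+\rho_v^+(F_v\cap\delta^+(v))\bigr)$. In
a standard network with capacities $c$ this is $c(F)$.

The set $F$ separates the ordered pair $(s,t)$ if $G-F$ has no path from $s$ to $t$.
It is a \emph{multicut} if for every $i$ it separates $(s_i,t_i)$ or $(t_i,s_i)$. The
separated demand $D(F)$ counts $D_i$ once for each of these two ordered pairs that
is separated. The \emph{sparsity} of $F$ is $\nu(F)/D(F)$.

We use the following consequence of the relaxations and the reduction in
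\cite[Sections 3 and 4.1]{CKRV}.

\begin{lemma}[\cite{CKRV}]\label{lem:reduction}
Suppose that $s_i$ and $t_i$ can reach each other for every $i$, and let $\beta$ be
the maximum concurrent flow. There is a standard network $H$ with
$V\subseteq V(H)$, capacities $c$ and nonnegative lengths $\ell$ such that
\[
\sum_e c(e)\ell(e)\le\beta\qquad\text{and}\qquad
\sum_iD_i\bigl(\dist_\ell(s_i,t_i)+\dist_\ell(t_i,s_i)\bigr)=1 .
\]
Edges of infinite capacity have length $0$ and contribute nothing to the first sum.
For every $F'\subseteq E(H)$ there is $F\subseteq E$ with $\nu(F)\le c(F')$ that
separates every ordered pair of nodes of $V$ separated by $F'$. If $\beta$ is the
maximum throughput flow, the same holds with the equation replaced by
$\dist_\ell(s_i,t_i)+\dist_\ell(t_i,s_i)\ge1$ for all $i$.
\end{lemma}

\section{Upper Bounds on Flow-Cut Gaps}

\begin{theorem}\label{thm:upper}
Consider a directed polymatroidal network with $k\ge3$ symmetric demands. There is a
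cut whose sparsity is $O(\log k\log\log k)$ times the maximum concurrent flow, and a
multicut whose cost is $O(\log k\log\log k)$ times the maximum throughput flow.
\end{theorem}

The proof of the next lemma is the region growing argument of \cite{Seymour,ENRS}.

\begin{lemma}\label{lem:hierarchy}
Let $H$ be a standard network with lengths $\ell$ and at most $2k$ terminals, and
let $W>\sum_ec(e)\ell(e)$. There are edge sets $F_\theta$, decreasing in $\theta>0$,
such that no strong component of $H-F_\theta$ contains terminals $s,t$ with
$\dist_\ell(s,t)\ge\theta$, and
$\int_0^\infty c(F_\theta)\,d\theta=O(W\log k\log\log k)$.
\end{lemma}

\begin{proof}
All distances are measured in $H$. For a node set $C$, let $\vol(C)$ be the sum of
$c(e)\ell(e)$ over the edges inside $C$, plus $W/(2k)$ for each terminal in $C$. Let
$\Delta(C)$ be the largest distance from one terminal of $C$ to another. We start
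with the strong components that contain terminals, and recursively split every
piece $C$ with $\Delta(C)>0$.

Choose terminals $s,t\in C$ with $\dist_\ell(s,t)=\Delta(C)$. For $0<r<\Delta(C)$ let
$S_r=\{v\in C:\dist_\ell(s,v)\le r\}$, let $\partial_r$ be the set of edges from
$S_r$ to $C\setminus S_r$, and put
\[
a(r)=\vol(S_r)+\sum_{(u,v)\in\partial_r}c(u,v)\bigl(r-\dist_\ell(s,u)\bigr),\qquad
b(r)=\min\{a(r),\vol(C)-a(r)\}.
\]
The function $a$ is nondecreasing, it has derivative $c(\partial_r)$ at all but
finitely many points, and $\vol(S_r)\le a(r)\le\vol(C)-\vol(C\setminus S_r)$. Hence
$2\le\vol(C)/b(r)\le4k$. The function $\ln\ln(\vol(C)/b(r))$ first decreases and
then increases, so its total variation is $O(\log\log k)$. Considering its
derivative, we find $r$ with
\[
\Delta(C)\,c(\partial_r)\le O(\log\log k)\cdot b(r)\ln\frac{\vol(C)}{b(r)}.
\]
Split $C$ into $S_r$ and $C\setminus S_r$, and set $F_C=\partial_r$.

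The function $\Psi(x)=x\ln(2kx/W)$ is nonnegative and increasing for $x\ge W/(2k)$.
The split lowers the sum of $\Psi(\vol(\cdot))$ over the pieces by at least
\[
\Psi(\vol(C))-\Psi(a(r))-\Psi(\vol(C)-a(r))\ge b(r)\ln\frac{\vol(C)}{b(r)}.
\]
That sum is initially at most $2W\ln(4k)$, so
$\sum_C\Delta(C)c(F_C)=O(W\log k\log\log k)$.

Let $F_\theta$ be the union of the sets $F_C$ with $\Delta(C)\ge\theta$. The bound on
the integral follows. Suppose a strong component of $H-F_\theta$ contains terminals
at distance at least $\theta$. Any piece that contains this component is split, and
the component lies on one side of the split. This is impossible because the
recursion ends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
A pair separated by the empty set gives a cut of sparsity $0$ and is irrelevant to
multicut. So we may apply Lemma~\ref{lem:reduction}, and then
Lemma~\ref{lem:hierarchy} with any $W>\beta$. For concurrent flow,
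\[
\int_0^\infty D(F_\theta)\,d\theta\ge
\sum_iD_i\max\{\dist_\ell(s_i,t_i),\dist_\ell(t_i,s_i)\}\ge\tfrac12,
\]
so some $F_\theta$ has sparsity $O(W\log k\log\log k)$. For throughput flow,
$F_{1/2}$ is a multicut of cost at most $2\int_0^\infty c(F_\theta)\,d\theta$.
Lemma~\ref{lem:reduction} carries these cuts back to $G$. There are finitely many
cuts, so we can let $W$ tend to $\beta$.
\end{proof}

\section{Lower Bounds on Flow-Cut Gaps}

Throughout this section
\[
\alpha(n)=c_0\,\frac{\log n\,\log\log n}{(\log\log\log n)^2},
\]
where $c_0>0$ is a sufficiently small absolute constant. All of our lower bounds
come from the following theorem.

\begin{theorem}\label{thm:graph}
For every sufficiently large $n$ there are a number $\gamma>2$ and a digraph with at
most $n$ nodes, whose edges are divided into \emph{paid} and \emph{free} edges, such
that:
\begin{itemize}
\item the number $m$ of paid edges satisfies $1\le m\le n$;
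\item every cycle contains at least $\gamma$ paid edges;
\item every set of paid edges that meets all cycles has size at least
$\alpha(n)\,m/\gamma$.
\end{itemize}
\end{theorem}

We prove it in Sections~\ref{sec:construction}--\ref{sec:coupling} and derive the
flow-cut gaps in Section~\ref{sec:gaps}. From now on intervals such as $[0,L)$
consist of integers, and all implied constants are absolute.

\subsection{Details of the construction}\label{sec:construction}

For an integer $g$ put
\[
K=g^2,\qquad M=K^g,\qquad U=gM^2,\qquad L=U^2,\qquad \eta=g^{-4}.
\]
Given $n$, take the largest $g$ with $U^4\le\log n$. Then
$\log\log n=\Theta(\log U)=\Theta(g\log g)$. Let
$B=\lfloor c_1\log n/(M\log g)\rfloor$ for a small absolute constant $c_1>0$. For
large $n$ we have $B\ge U^3$.

Regard $0,\ldots,M-1$ as the leaves, from left to right, of the complete $K$-ary
tree of height $g$. Leaves have height $0$. Let $h(q,j)$ be the height of the lowest
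common ancestor of $q$ and $j$. Define $w^j\in\Z^j$ by
\[
w^j_q=U K^{-h(q,j)}\qquad(0\le q<j).
\]
Its entries are positive multiples of $M$ and are at most $U$. Call $j$ a
\emph{level} if the $g$ base-$K$ digits of $j-1$ sum to at most $g(K-1)/2$ and the last
digit is not $K-1$. The set $J\subseteq[1,M)$ of levels has size at least
$M/2-M/K\ge M/3$.

The next lemma supplies the group. Its two parts are proved in
Appendix~\ref{app:group} by the usual random arguments for Cayley expanders
\cite{AlonRoichman} and tree codes \cite{Schulman}.

\begin{lemma}\label{lem:group}
There are an abelian group $\Gamma$ with $\log|\Gamma|=O(MB\log g)$, subgroups
$\Gamma_j$ and sets $A_j\subseteq\Gamma_j$, for $j\in J$, with the following
properties.
\begin{enumerate}
\item[(i)] If $X$ and $Y$ each have density at least $\eta$ in the same coset of
$\Gamma_j$, then $x+a\in Y$ for some $x\in X$ and $a\in A_j$.
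\item[(ii)] Suppose a nonempty sum with $n_j$ terms from $A_j$ for each $j$,
repetitions allowed, equals $0$. Let $i$ be least with $n_i>0$. Then either
$n_i>g^3B$, or $\sum_{i\le j<i+d}n_j>Bd$ for every $1\le d\le M-i$.
\end{enumerate}
\end{lemma}

The digraph $G$ has node set $V=\Gamma\times[0,2^B)^{M+1}$. If $c_1$ is small enough
then $|V|\le n$. In a node $(x,f)$ we call $f_0,\ldots,f_M$ the \emph{counters}. Let
$e_0,\ldots,e_M$ be the unit vectors and $\one=e_0+\cdots+e_{M-1}$. The following
edges are present whenever both ends are nodes.
\begin{itemize}
\item \emph{Increments:} $(x,f)\to(x,f+e_q)$ for $0\le q\le M$.
\item \emph{Edges of level $j\in J$:} $(x,f)\to(x+a,f')$, where $a\in A_j$ and
$f'_q=f_q+w^j_q$ for $q<j$. The counters $f'_j,\ldots,f'_M$ are arbitrary.
\item \emph{Paid edges:} $(x,f+\one)\to(x,f+e_M)$.
\end{itemize}
Edges of the first two kinds are free. The number of paid edges satisfies
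$1\le m\le|V|$.

\begin{lemma}\label{lem:girth}
Every cycle of $G$ contains at least $\gamma=UBg/8$ paid edges.
\end{lemma}

\begin{proof}
Paid edges increase $f_M$, and increments decrease no counter, so every cycle uses
an edge of some level. Suppose it uses $n_j$ edges of level $j$. Let $i$ be least
with $n_i>0$, and let $q=i-1$. Along the cycle, counter $q$ is decreased only by paid
edges, each time by $1$. So there are at least $\sum_jn_jw^j_q$ paid edges.

Apply Lemma~\ref{lem:group}(ii). Since $h(q,i)=1$, the case $n_i>g^3B$ gives more than
$g^3B\cdot U/K=UBg$ paid edges. In the other case let $q_a$ be the digit of $q$ in
place $K^{a-1}$. The leaves $j>q$ with $h(q,j)\le a$ form an interval that starts at
$i$ and has length at least $(K-1-q_a)K^{a-1}$. Using
$K^{-h}\ge\frac12\sum_{a=h}^gK^{-a}$ and the bound on the digit sum of $q$, we get
\[
\sum_jn_jw^j_q\ \ge\ \frac U2\sum_{a=1}^gK^{-a}\sum_{j:\,h(q,j)\le a}n_j
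\ \ge\ \frac{UB}{2K}\sum_{a=1}^g(K-1-q_a)\ \ge\ \frac{UBg}8 .\qedhere
\]
\end{proof}

\subsection{From cuts to labelings}

We replace a feedback arc set by an object in which the counters are examined one
after another. A function on $\Z^p$ ignores any further coordinates of its argument.
A \emph{tile} is a translate of $[0,L)^p$ by an element of $L\Z^p$.

\begin{defn}
A \emph{labeling} is a sequence of maps $\sigma_p$, $1\le p\le M$, from
$\Gamma\times\Z^p$ to totally ordered sets, such that:
\begin{enumerate}
\item[(L1)] $\sigma_p(x,u)$ is nondecreasing in each coordinate of $u$.
\item[(L2)] If $\sigma_{p+1}(x,u)=\sigma_{p+1}(x,u')$ then
$\sigma_p(x,u)=\sigma_p(x,u')$.
\item[(L3)] If $j\in J$, $a\in A_j$ and $p\le j$, then
$\sigma_p(x+a,u+w^j)\ge\sigma_p(x,u)$. The inequality is strict when $p=j$.
\item[(L4)] The equality $\sigma_p(x,u)=\sigma_p(x,u')$ holds only if $u,u'$ lie in the
same tile, and it is preserved when one element of $L\Z^p$ is added to both.
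\end{enumerate}
Its \emph{density} is $\Pr[\sigma_M(x,u+\one)\ne\sigma_M(x,u)]$, for uniform
$x\in\Gamma$ and $u\in[0,L)^M$.
\end{defn}

\begin{lemma}\label{lem:labeling}
If a set $F$ of paid edges meets all cycles of $G$, then there is a labeling of
density at most $2|F|/|V|+11M/U^2$.
\end{lemma}

\begin{proof}
Let $\pi:V\to[1,n]$ be a topological numbering of $G-F$. It increases along all free
edges, and in particular it is increasing in each counter.

For positive integers $b\le c$, let $\langle b,c\rangle$ be the unique integer in
$[b,c]$ divisible by the highest power of $2$. We use three properties of it.
A subinterval that contains $\langle b,c\rangle$ has the same value. Along an
increasing chain of subintervals of $[1,n]$ the value changes at most $\log n$ times.
Finally, $\langle b,c\rangle$ is nondecreasing in $b$ and $c$: if $b\le b'$, $c\le c'$
and $\langle b',c'\rangle<\langle b,c\rangle$, then both values lie in both intervals,
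contrary to uniqueness.

Put $\Lambda=U^2\lceil\log n\rceil$, $\ell_i=UL(4\Lambda)^i$ and $\ell^*=3\ell_{U^2}$.
Choose $i\in[0,U^2)$ uniformly and write $\ell=\ell_i$. Then choose
$S\in[\Lambda\ell,2\Lambda\ell)$ and $o\in[\ell^*,2^B-\ell^*)^{M+1}$ uniformly and
independently. Since $\log\ell^*=O(U^2\log U)$ and $B\ge U^3$, the point $o$ ranges over
at least half of all counter vectors. Every counter vector used below is within
$\ell^*$ of $o$ in each coordinate. Define
\begin{align*}
\pi_p(x,u;s)&=\pi\bigl(x,\ o+(u_0,\ldots,u_{p-1},s,\ldots,s)\bigr),\\
\tau_p(x,u)&=\bigl\langle\pi_p(x,u;Uu_0-S),\ \pi_p(x,u;Uu_0+S)\bigr\rangle
\qquad\text{for }u\in[0,L)^p .
\end{align*}
The map $\tau_p$ is nondecreasing in $u$. Let $p\le j$ and $a\in A_j$. Every entry of
$w^j$ is at most $Uw^j_0$, so an edge of level $j$ followed by increments gives
$\pi_p(x,u;s)<\pi_p(x+a,u+w^j;s+Uw_0^j)$. When $p=j$, a single edge gives
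$\pi_j(x,u;s)<\pi_j(x+a,u+w^j;s')$ for all $s,s'$. Thus $\tau_p$ satisfies (L3) inside
$[0,L)^p$.

For $u\in\Z^p$ let $\bar u\in[0,L)^p$ be its residue, and let
\[
\sigma_p(x,u)=\bigl(\lfloor u_0/L\rfloor,\ \tau_1(x,\bar u),\ \ldots,\
\lfloor u_{p-1}/L\rfloor,\ \tau_p(x,\bar u)\bigr),
\]
ordered lexicographically. Properties (L2) and (L4) are immediate. For (L1) and (L3),
consider the first floor that changes. It increases, and all entries before it weakly
increase. If no floor changes, the properties of the maps $\tau_p$ apply directly.

It remains to bound the expected density. Choose $x$ and $u\in[0,L)^M$ uniformly, and
set $u_M=0$. The point $u+\one$ leaves the tile with probability at most $M/U^2$. The
paid edge from $(x,o+u+\one)$ to $(x,o+u+e_M)$ is in $F$ with probability at most
$2|F|/|V|$. For each $p$ we exclude two more events. Write
\[
\psi(s)=\pi_p(x,u;s),\quad \psi'(s)=\pi_p(x,u+\one;s),\quad
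\theta=Uu_0,\quad s^\pm=\theta+U\pm S+\ell .
\]
Call $s$ \emph{$r$-blocked} if $\psi'(s-r)>\psi(s+r)$.
\begin{itemize}
\item The first event is that $s^+$ or $s^-$ is $\ell_i$-blocked but not
$\ell_{i+1}$-blocked. For fixed $p$, being $r$-blocked is a property of the node
$(x,o+(u_0,\ldots,u_{p-1},s,\ldots,s))$, and it becomes stronger as $r$ grows. So each
node is bad for at most one $i$. Given $i,S,u$, the node belonging to $s^\pm$ is
uniform on at least half of $V$. The event therefore has probability at most $4/U^2$.
\item The second event is that $\langle\psi(\theta-S'),\psi(\theta+S')\rangle$ is not
constant for $S'\in[S-3\ell,S+3\ell]$. Its probability is at most
$6\ell\log n/(\Lambda\ell)\le6/U^2$.
\end{itemize}
Suppose none of these events occurs. The paid edge gives $\psi'(0)<\psi(L)$. Since
$|s^\pm|+L\le\ell_{i+1}$, neither of $s^\pm$ is $\ell_{i+1}$-blocked, and hence neither
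is $\ell$-blocked. So $\psi'(\theta+U\pm S)\le\psi(\theta\pm S+3\ell)$, and
\[
\tau_p(x,u)\le\tau_p(x,u+\one)\le
\bigl\langle\psi(\theta-S+3\ell),\ \psi(\theta+S+3\ell)\bigr\rangle=\tau_p(x,u).
\]
The equality holds because the last interval contains the interval for $S'=S-3\ell$
and is contained in the one for $S'=S+3\ell$. This is true for every $p$, so
$\sigma_M(x,u+\one)=\sigma_M(x,u)$. Some choice of $i,S,o$ now gives the stated
density.
\end{proof}

\subsection{The density of a labeling}

The main step in the proof of Theorem~\ref{thm:graph} is the following lemma.

\begin{lemma}\label{lem:density}
There is an absolute constant $\eps_0>0$ such that, for large $g$, every labeling has
density at least $\eps_0M/U$.
\end{lemma}

Fix a labeling of density $\eps M/U$, with $0<\eps\le1$. In this subsection we prove
two estimates for a random leaf $j\in[0,M)$. Here $j$, $x\in\Gamma$ and $t\in[0,L)^M$ are
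independent and uniform. By (L4), translating $t$ by a fixed vector does not change
the probability of an event defined by equalities between labels.

Identify each node $Q$ of the tree with its set of leaves. Write $\one_Q$ for its
indicator vector, $t_{<Q}$ for the coordinates of $t$ to its left, and $\sigma_Q$ for
$\sigma_{1+\max Q}$. If $Q$ has height $a<g$, its \emph{step} is
$w_Q=UK^{-a-1}\one_Q$. The \emph{blocks} of $j$ are the left siblings of $j$ and of its
ancestors, listed from left to right as $Q_1,\ldots,Q_R$. They partition $[0,j)$, and
\[
w^j=w_{Q_1}+\cdots+w_{Q_R},\qquad R\le gK=g^3 .
\]

Given $x$ and values $y$ for the coordinates to the left of $Q$, a \emph{run} is a
maximal progression $v,v+w_Q,v+2w_Q,\ldots$ in $\Z^Q$ on which $\sigma_Q(x,y,\cdot)$ is
constant. By (L4) the set $[0,L)^Q$ is a disjoint union of runs. Let $I(v)$ be the run
containing $v$. For uniform $v\in[0,L)^Q$ define
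\[
\mu_Q(x,y)=\E_v\frac1{|I(v)|},\qquad
\kappa_Q(x,y)=\E_v\frac1{|I(v)|^2},\qquad
d_Q=\kappa_Q+\max\{\mu_Q-1/K,\,0\}.
\]
The first estimate says that short runs are rare, even in total over all $g$ scales.

\begin{lemma}\label{lem:short}
$\Pr\bigl[\sum_{r=1}^Rd_{Q_r}(x,t_{<Q_r})>\sqrt\eps\,\bigr]\le6\sqrt\eps$.
\end{lemma}

\begin{proof}
Put $s_a=U/(gK^a)$. For $Q$ of height $a$, let $y_Q(s)$ be the conditional probability,
given $x$ and $t_{<Q}$, that $\sigma_Q(x,t+s\one_Q)\ne\sigma_Q(x,t)$. Then
$y_Q(is)\le i\,y_Q(s)$ for positive integers $i$. Let $\Phi_Q=g\,y_Q(s_a)$. Let $\Phi'_Q$
equal $\Phi_Q$ if $\Phi_Q\le1$, and $0$ otherwise. Since $s_g=M$, the root satisfies
$\E\Phi_Q\le gM\cdot\eps M/U=\eps$.

For $a<g$ let $Y_Q=g^3y_Q(s_{a+1})$. The step of $Q$ has entries $gs_{a+1}=s_a/g$. Hence
$\mu_Q=y_Q(gs_{a+1})$ and $y_Q(s_a)=\E_v\min\{1,g/|I(v)|\}$, and
$\Phi_Q\le K\mu_Q\le Y_Q$. For every integer $i\ge1$,
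\[
\frac1{i^2}\le\frac1i-\frac1g\min\Bigl\{1,\frac gi\Bigr\}+\frac1{gi},
\]
so $K\kappa_Q\le Y_Q-\Phi_Q+Y_Q/g$. Also $\max\{Y_Q-1,0\}\le Y_Q-\Phi'_Q$. Therefore
\begin{equation}\label{eq:defect}
Kd_Q\le2(Y_Q-\Phi'_Q)+Y_Q/g .
\end{equation}

Let $\mathcal E_Q$ be the event $\sigma_Q(x,t+s_{a+1}\one_Q)\ne\sigma_Q(x,t)$. Call the
root \emph{live}. Call a child $Q$ of $P$ live if $P$ is live, $\Phi_P\le1$, and
$\mathcal E_{Q'}$ fails for every left sibling $Q'$ of $Q$. The indicator $\chi_Q$ that
$Q$ is live depends only on $x$ and $t_{<Q}$. For the children $Q$ of $P$, the events
``$Q$ is live and $\mathcal E_Q$ holds'' are disjoint. By (L1) and (L2) each of them
implies $\sigma_P(x,t+s_{a+1}\one_P)\ne\sigma_P(x,t)$. Thus
\begin{equation}\label{eq:children}
\sum_Q\frac{\E[\chi_QY_Q]}{g^3}
=\Pr[\mathcal E_Q\text{ holds for a live child $Q$ of }P]
\le\frac{\E[\chi_P\Phi'_P]}g .
\end{equation}
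Let $b_a$ and $c_a$ be the averages of $\E[\chi_QY_Q]$ and $\E[\chi_Q\Phi'_Q]$ over the
nodes of height $a$. Since $K=g^2$, \eqref{eq:children} gives
$c_a\le b_a\le c_{a+1}\le\eps$. Hence $\sum_{a<g}(b_a-c_a)\le\eps$.

If the leaf $j$ is not live, its lowest live ancestor $P$ has $\Phi_P>1$ or has a live
child $Q$ for which $\mathcal E_Q$ holds. The first case has probability at most $\eps$
at the root. Elsewhere it implies $Y_P-\Phi'_P>1$, so it has probability at most
$\sum_a(b_a-c_a)\le\eps$. By \eqref{eq:children} the second case has probability at most
$\sum_{a=1}^gc_a/g\le\eps$. So $j$ is live with probability at least $1-3\eps$.

If $j$ is live, so are its blocks. Each of the $M/K^a$ nodes of height $a$ is a block
of $j$ with probability at most $K^{a+1}/M$. By \eqref{eq:defect},
\[
\E\Bigl[\chi_j\sum_rd_{Q_r}\Bigr]\le\sum_{a<g}\bigl(2(b_a-c_a)+b_a/g\bigr)\le3\eps .
\]
Markov's inequality completes the proof.
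\end{proof}

The second estimate concerns a step in one block that changes the label only when a
later block is examined. For $1\le q<r\le R$ let
\[
\beta_{q,r}=\Pr_{x,t}\bigl[\,\sigma_{Q_{r-1}}(x,t+w_{Q_q})=\sigma_{Q_{r-1}}(x,t)
\ \text{ and }\ \sigma_{Q_r}(x,t+w_{Q_q})\ne\sigma_{Q_r}(x,t)\,\bigr].
\]

\begin{lemma}\label{lem:late}
$\E_j\sum_{q<r}e^{16(r-q)/K}\beta_{q,r}=O(\eps)$.
\end{lemma}

\begin{proof}
We first show that the density controls the sum of the boundaries in all coordinate
directions. The same additivity governs the cost of blocking cycles in the
$\ell_\infty$ torus \cite{BKLO}. Fix $x$, and let $C\subseteq[0,L)^M$ be the set of points
with a given value of $\sigma_M(x,\cdot)$. Put $C_0=\{t\in C:t+\one\in C\}$ and
$C_{i+1}=C_i\cup(C_i+e_i)$. By (L1), $C_M\subseteq C$. If $t\in C_0$ and $t+Me_i\notin C$,
then one of $t+e_i,\ldots,t+Me_i$ lies in $C_{i+1}\setminus C_i$. So at most
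$|C\setminus C_0|+M|C_{i+1}\setminus C_i|$ points $t\in C$ have $t+Me_i\notin C$. The sum
over $i$ is at most $2M|C\setminus C_0|$, and hence
\begin{equation}\label{eq:additive}
\sum_{i<M}\Pr[\sigma_M(x,t+Me_i)\ne\sigma_M(x,t)]\le2\eps M^2/U .
\end{equation}

For $i<p<M$, let $z_{i,p}$ be the probability that $t$ and $t+Me_i$ have the same value
of $\sigma_p(x,\cdot)$ and different values of $\sigma_{p+1}(x,\cdot)$. By (L2) and
\eqref{eq:additive}, $\sum_{i,p}z_{i,p}\le2\eps M^2/U$. Walk from $t$ to $t+w_{Q_q}$ by
making $w^j_i/M$ moves $Me_i$ for each $i\in Q_q$. In the event defining $\beta_{q,r}$,
the label $\sigma_{Q_{r-1}}$ is constant along the walk by (L1), while $\sigma_{Q_r}$
changes. So
\[
\beta_{q,r}\le\sum_{i\in Q_q}\ \sum_{p\in Q_r}\frac{w^j_i}M\,z_{i,p}.
\]
Fix $i<p$ and let $a=h(i,p)$. Suppose $i\in Q_q$ and $p\in Q_r$ lie in different blocks
of $j$. Then $h(i,j)=a$, the number $b=h(p,j)$ is at most $a$, and $r-q\le K(a-b+1)$. At
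most $K^b$ leaves $j$ have $h(p,j)=b$. The coefficient of $z_{i,p}$ in the expectation is
therefore at most
\[
\frac U{M^2}\sum_{b\le a}K^{b-a}e^{16(a-b+1)}=O(U/M^2),
\]
once $K\ge2e^{16}$. The lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:density}}\label{sec:coupling}

At least a third of the leaves are levels. By Lemmas~\ref{lem:short}
and~\ref{lem:late} we can fix a level $j$ and a coset $X$ of $\Gamma_j$ such that, with
$x$ now uniform in $X$,
\begin{equation}\label{eq:good}
\Pr\nolimits_0\Bigl[\sum_rd_{Q_r}(x,t_{<Q_r})>\sqrt\eps\Bigr]
+\sum_{q<r}e^{16(r-q)/K}\beta_{q,r}=O(\sqrt\eps).
\end{equation}
Here $\Pr_0$ refers to uniform $t$, and $\beta_{q,r}$ is also computed with $x\in X$. From
now on subscripts on points refer to blocks. We write $\sigma^r=\sigma_{Q_r}$,
$w_r=w_{Q_r}$ and $\Omega_r=[0,L)^{Q_r}$. We write $w$ for $w^j$, truncated to the blocks
at hand.

We will construct two random points $u$ and $t$, one block at a time. The point $u$ is
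independent of $x$ and stays away from the places where labels change. The point $t$
depends on $x$ and has the same label as $u$. Its distribution is close enough to
uniform for \eqref{eq:good} to be useful.

\paragraph{Consequences of expansion:}
Let $\med^r(y)$ be a median of $\sigma^r(x,y)$ over $x\in X$. For every point $y$,
\begin{equation}\label{eq:median}
\Pr_x[\sigma^r(x,y+w)<\med^r(y)]<\eta,\qquad
\Pr_x[\sigma^r(x,y-w)>\med^r(y)]<\eta .
\end{equation}
Indeed, if the first bound failed, Lemma~\ref{lem:group}(i) would give $x$ and $a\in A_j$
with $\sigma^r(x,y)\ge\med^r(y)>\sigma^r(x+a,y+w)$, contrary to (L3). The second is
symmetric. Also, for every $y$,
\begin{equation}\label{eq:strict}
\Pr_x[\sigma^R(x,y+w)=\sigma^R(x,y)]<2\eta .
\end{equation}
Otherwise take the upper and lower halves of this set of $x$, ordered by
$\sigma^R(x,y)$ and sharing the middle element if necessary.
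Lemma~\ref{lem:group}(i) gives $x$ in the upper half and $x+a$ in the lower half. Then
$\sigma^R(x+a,y+w)=\sigma^R(x+a,y)\le\sigma^R(x,y)$. This contradicts (L3), because
$\sigma^R=\sigma_j$.

\paragraph{The point $u$:}
Given $u_{<r}$, call $v\in\Omega_r$ \emph{safe} if
\[
\med^r(u_{<r}-w,\ v-3w_r)\ \ge\ \med^r(u_{<r}+w,\ v+3w_r).
\]
By \eqref{eq:median} and (L1), for each $v$ the following holds for all but a $2\eta$
fraction of $x\in X$:
\begin{align}
\sigma^r(x,u_{<r},v-2w_r)&=\sigma^r(x,u_{<r},v+2w_r)&&\text{if $v$ is safe,}
\label{eq:safe}\\
\sigma^r(x,u_{<r}-2w,v-4w_r)&<\sigma^r(x,u_{<r}+2w,v+4w_r)&&\text{if $v$ is unsafe.}
\label{eq:unsafe}
\end{align}
Call $v$ \emph{exceptional} for $x$ if the relevant statement fails. Let $\xi_r$ be the
density of exceptional points in $\Omega_r$.

Let $N_r$ be the set of unsafe points if it has density at most $8/K$. Otherwise let
$N_r$ be a subset of it of density exactly $8/K$, chosen as a function of $u_{<r}$; note
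that $K$ divides $L$. Choose $u_r$ uniformly from $\Omega_r\setminus N_r$. The whole
sequence $u$ is independent of $x$, so $\E\xi_r\le2\eta$.

\paragraph{The point $t$:}
Let $I$ be the run of $\sigma^r(x,u_{<r},\cdot)$ that contains $u_r$. If
$|I\cap N_r|>16$, put $t_r=u_r$. Otherwise suppose $u_r$ is the $i$th point of
$I\setminus N_r$. Choose a real number $\omega$ uniformly with $i-1<\omega\le i$, and let
$t_r$ be the point of $I$ with index $\lceil\omega|I|/|I\setminus N_r|\rceil$. Given such a
run $I$, the point $t_r$ is uniform on it. In both cases $t_r$ lies in the run of $u_r$,
at most $16$ steps away.

Given the past $(x,u_{<r},t_{<r})$, the distribution of $t_r$ relative to the uniform
distribution on $\Omega_r$ has density
\[
\zeta_r(v)=\frac{1-\varphi(v)}{1-\E_v\varphi},\qquad\text{where }\quad
\varphi(v)=\begin{cases}
|I(v)\cap N_r|/|I(v)|&\text{if }|I(v)\cap N_r|\le16,\\
1_{N_r}(v)&\text{otherwise.}
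\end{cases}
\]
Here $\E_v\varphi\le8/K$ is the density of $N_r$. In particular the conditional densities
of $u_r$ and $t_r$ are at most $2$. Put $Z_r=\prod_{i\le r}\zeta_i(t_i)$. For any event
$\mathcal A$ determined by $(x,t_{\le r})$, integrating out $t_r,\ldots,t_1$ in turn gives
$\E[1_{\mathcal A}/Z_r]\le\Pr_0[\mathcal A]$. Hence
\begin{equation}\label{eq:change}
\Pr[\mathcal A\text{ and }Z_r\le10]\le10\Pr\nolimits_0[\mathcal A].
\end{equation}

\paragraph{Comparing the two points:}
The \emph{hybrids} of stage $r$ are the points
\[
(t_1,\ldots,t_q,\ u_{q+1}\pm2w_{q+1},\ldots,u_r\pm2w_r),\qquad0\le q\le r,
\]
with the same sign throughout. Stage $r$ is \emph{tied} if $\sigma^r(x,\cdot)$ is constant
on its hybrids. Stage $0$ is tied by convention. Put $d_r=d_{Q_r}(x,t_{<r})$. Stage
$r\ge1$ is \emph{active} if all earlier stages are tied, $Z_i\le10$ for all $i<r$, and
$d_1+\cdots+d_r\le\sqrt\eps$. The indicator $\iota_r$ of this event is determined by the
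past, and the active stages form an initial segment.

Let $\cD_r$ be the set of $v\in\Z^{Q_r}$ for which $\sigma^r(x,\cdot,v)$ is not constant on
the hybrids of stage $r-1$. It is periodic by (L4); let $\delta_r$ be its density. The
hybrids of stage $r-1$ include $t_{<r}$ and $u_{<r}\pm2w$. So for $v\notin\cD_r$ their common
label is also $\sigma^r(x,u_{<r},v)$, by (L1).

\begin{claim}\label{cl:differ}
$\sum_r\E[\iota_r\delta_r]=O(\sqrt\eps)$.
\end{claim}

\begin{proof}
Choose $v\in\Omega_r$ uniformly, and suppose that stage $r$ is active and $v\in\cD_r$. Then
two consecutive hybrids of stage $r-1$ with the same sign have the same value of
$\sigma^{r-1}$, but different values of $\sigma^r$ when $v$ is appended. They differ in a
single block $q<r$, where they equal $t_q$ and $u_q\pm2w_q$. These are at most $18$ steps
apart. By (L1), for some integer $i$ with $|i|\le18$ the point
\[
(t_{<q},\ t_q+iw_q,\ u_{q+1}\pm2w_{q+1},\ldots,u_{r-1}\pm2w_{r-1},\ v)
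\]
belongs to the event that defines $\beta_{q,r}$. Given $(x,u_{\le q},t_{\le q})$, the tuple
$(u_{q+1},\ldots,u_{r-1})$ has density at most $(1-8/K)^{-(r-q)}\le e^{16(r-q)/K}$. Also
$Z_q\le10$. By \eqref{eq:change} and (L4), each choice of $q$, $i$ and sign contributes at
most $10e^{16(r-q)/K}\beta_{q,r}$. Now apply \eqref{eq:good}.
\end{proof}

\begin{claim}\label{cl:step}
Condition on a past for which stage $r$ is active, and let
$\theta_r=d_r+\delta_r+\xi_r$. Then stage $r$ is tied with probability $1-O(\theta_r)$, and
$\E\,\zeta_r(t_r)\le1+O(\theta_r)$.
\end{claim}

\begin{proof}
Let $\mu$ and $\kappa$ be the values of $\mu_{Q_r}$ and $\kappa_{Q_r}$ at $(x,u_{<r})$. A run
for $u_{<r}$ that neither contains nor is adjacent to a point of $\cD_r\cap\Omega_r$ is also
a run for $t_{<r}$. There are at most $3\delta_r|\Omega_r|$ other runs, and each contributes
at most $1/|\Omega_r|$ to $\mu$ and to $\kappa$. Therefore
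\[
\mu\le1/K+3\theta_r,\qquad\kappa\le3\theta_r .
\]
In the rest of the proof, runs are those for $u_{<r}$. Call an unsafe point \emph{stray}
if it is not among the first four or last four points of its run. If $v$ is stray and
$v\pm4w_r\notin\cD_r$, then the two sides of \eqref{eq:unsafe} are equal, so $v$ is
exceptional. Stray points thus have density at most $\xi_r+2\delta_r\le2\theta_r$. Unsafe
points have density at most $8\mu+2\theta_r\le8/K+26\theta_r$, so the unsafe points outside
$N_r$ have density at most $26\theta_r$.

Hence, with probability $1-O(\theta_r)$, the point $u_r$ is safe and not exceptional, and
none of $u_r-2w_r$, $u_r+2w_r$ and $t_r$ is in $\cD_r$. By \eqref{eq:safe} these three
points lie in the run of $u_r$. Appending any of them to any hybrid of stage $r-1$
therefore gives the label $\sigma^r(x,u_{\le r})$. So stage $r$ is tied.

Finally, $\E\,\zeta_r(t_r)=\E_v\zeta_r(v)^2\le1+4\E_v\varphi^2$. On a run with at most $16$
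points of $N_r$ we have $\varphi(v)\le16/|I(v)|$. On any other run, at least half of the
points of $N_r$ are stray. So $\E_v\varphi^2\le256\kappa+4\theta_r=O(\theta_r)$.
\end{proof}

We now finish the proof of Lemma~\ref{lem:density}. By Claim~\ref{cl:differ} and the
definition of an active stage,
\[
\vartheta:=\sum_r\E[\iota_r\theta_r]\le\sqrt\eps+O(\sqrt\eps)+2\eta R=O(\sqrt\eps+1/g).
\]
Let $r^*$ be the last active stage, or $0$ if there is none. If stage $R$ is not tied, one
of the following occurs.
\begin{itemize}
\item Stage $r^*$ is not tied. By Claim~\ref{cl:step} this has probability
$O(\vartheta)$.
\item $Z_{r^*}>10$. By Claim~\ref{cl:step},
$\E Z_{r^*}=1+\sum_r\E[\iota_rZ_{r-1}(\zeta_r(t_r)-1)]\le1+O(\vartheta)$. So this has
probability at most $1/10+O(\vartheta)$.
\item For some $r<R$ we have $Z_r\le10$, and $r+1$ is the first index at which
$d_1+d_2+\cdots$ exceeds $\sqrt\eps$. The latter events are disjoint and are determined by
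$(x,t_{\le r})$. By \eqref{eq:change} and \eqref{eq:good} the total probability is
$O(\sqrt\eps)$.
\end{itemize}
So stage $R$ is tied with probability at least $9/10-O(\sqrt\eps+1/g)$. When it is tied,
$\sigma^R(x,u-2w)=\sigma^R(x,u+2w)$, and so $\sigma^R(x,u)=\sigma^R(x,u+w)$ by (L1). Since $u$ is
independent of $x$, \eqref{eq:strict} bounds the probability of this by $2\eta$. For large
$g$ it follows that $\eps$ is at least an absolute constant. \qed

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Take $G$ and $\gamma=UBg/8$ as in Lemma~\ref{lem:girth}, and let $F$ be a set of paid edges
that meets all cycles. Lemmas~\ref{lem:labeling} and~\ref{lem:density} give
$|F|\ge\eps_0M|V|/(4U)$ for large $n$. Since $m\le|V|$,
\[
\frac{|F|\,\gamma}m\ \ge\ \frac{\eps_0MBg}{32}
\ =\ \Omega\Bigl(\log n\cdot\frac g{\log g}\Bigr).
\]
As $g\log g=\Theta(\log\log n)$, we have
$g/\log g=\Theta\bigl(\log\log n/(\log\log\log n)^2\bigr)$.
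\end{proof}

\subsection{Multicut and sparsest cut}\label{sec:gaps}

\begin{theorem}\label{thm:lower}
For every sufficiently large $k$ there is a standard directed network, with at most $k$
nodes and at most $k$ symmetric demands, in which the minimum multicut is at least
$\alpha(k)/2$ times the maximum throughput flow. There is also such a network in which the
minimum sparsity is at least $\alpha(k)/2$ times the maximum concurrent flow. Both flows
are positive.
\end{theorem}

\begin{proof}
Take the digraph of Theorem~\ref{thm:graph} with $n=k$, and write $\alpha=\alpha(n)$. The
set of all paid edges meets every cycle, so $\alpha\le\gamma$. Give capacity $1$ to paid
edges and capacity $n$ to free edges. Let the demand pairs be the ends of the paid edges.
Two paths in opposite directions between distinct nodes together contain a cycle. So
every feasible flow has $\gamma\sum_iR_i\le m$, and the throughput is at most $2m/\gamma$.
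It is positive because the digraph has a cycle.

A multicut meets every cycle, since a cycle joins the ends of its paid edges in both
directions. A multicut that contains a free edge costs at least $n\ge\alpha m/\gamma$. Any
other multicut costs at least $\alpha m/\gamma$ by Theorem~\ref{thm:graph}. This proves the
first statement.

For the second, repeat the following step. Discard the paid edges that lie on no cycle,
and stop if no paid edge remains. Otherwise put a unit demand on the ends of each
remaining paid edge. The maximum concurrent flow is positive and, as above, at most
$1/\gamma$. If this instance has gap at least $\alpha/2$, we are done. If not, it has a cut
$F$ of sparsity less than $\alpha/(2\gamma)\le1/2$. Since $D(F)\le2n$, this cut consists of
paid edges. Delete it. At least $D(F)/2$ paid edges are now deleted or lie on no cycle.

If the process never found an instance with gap at least $\alpha/2$, the deleted cuts
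together would meet every cycle and have fewer than $\alpha m/\gamma$ edges. This
contradicts Theorem~\ref{thm:graph}.
\end{proof}

A \emph{directed low-diameter decomposition} with diameter $\Delta$ and loss $\beta$ is a
random edge set $F$ with two properties \cite{BFHL}. Any two nodes in the same strong
component of $G-F$ are at distance at most $\Delta$ in $G$, and
$\Pr[e\in F]\le\beta\ell(e)/\Delta$ for every edge $e$.

\begin{corollary}\label{cor:fas}
For every sufficiently large $n$ there is an unweighted digraph with at most $n$ nodes
whose minimum feedback arc set is $\Omega(\alpha(n))$ times its fractional optimum, which
is positive. There is also a digraph with at most $n$ nodes and positive lengths for
which, for some $\Delta$, every directed low-diameter decomposition has loss
$\Omega(\alpha(n))$.
\end{corollary}

\begin{proof}
In the digraph of Theorem~\ref{thm:graph}, replace each free edge by $n$ parallel paths
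with two edges. A feedback arc set with fewer than $n$ edges leaves one path of each bundle
intact, so every feedback arc set has at least $\alpha(n)m/\gamma$ edges. Putting weight
$1/\gamma$ on each paid edge gives a fractional solution of value $m/\gamma$. The new digraph
has at most $2n^3$ nodes, and $\alpha(2n^3)=\Theta(\alpha(n))$.

For the second statement, give length $1$ to the paid edges of the original digraph and
length $n^{-4}$ to its free edges. Take $\Delta=\gamma/3$. Then $F$ must meet every cycle.
If $\beta\le n$, then with probability at least $1/2$ it contains no free edge. Counting the
expected number of paid edges in $F$ gives $3\beta m/\gamma\ge\alpha(n)m/(2\gamma)$.
\end{proof}

\section{Conclusions}

For symmetric demands in directed networks, standard or polymatroidal, the worst-case
flow-cut gap is $\log k\,(\log\log k)^{1-o(1)}$ for both sparsest cut and multicut. It is
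thus of strictly larger order than in undirected networks.

We have not determined the exact order: the bounds differ by a factor
$O((\log\log\log k)^2)$. One factor of $\log\log\log k$ comes from the branching number
$K=g^2$, which makes the errors of the $g$ scales summable. The other comes from the
expansion parameter $\eta=g^{-4}$, which costs a factor $\log g$ in $\log|\Gamma|$. A version
of the construction with both $K$ and $\eta$ constant would be the natural route to showing
that Seymour's bound is tight.

\appendix
\section{Proof of Lemma~\ref{lem:group}}\label{app:group}

Let $N=g^{12}B$, and let $P$ be a prime with $g^3B<P\le2g^3B$. Let $\mathcal V$ be a vector
space over $\mathbb F_P$ with $\exp(g^{7/2}B)\le|\mathcal V|\le P\exp(g^{7/2}B)$. For
$s\le N'$, the number of multisets of size at most $s$ from a set of size $N'$ is
$\binom{N'+s}{s}\le(2eN'/s)^s$.

Choose $v_1,\ldots,v_N\in\mathcal V$ independently and uniformly. For a nontrivial character
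$\chi$ of $\mathcal V$, Hoeffding's inequality applied to the real and imaginary parts gives
\[
\Pr\Bigl[\Bigl|\frac1N\sum_l\chi(v_l)\Bigr|\ge\eta\Bigr]\le4e^{-N\eta^2/4}
=4e^{-g^4B/4}=o(1/|\mathcal V|).
\]
The sum over a nonempty multiset of at most $g^3B$ indices is uniform in $\mathcal V$, because
all multiplicities are less than $P$. There are at most
$(2eg^9)^{g^3B}=o(|\mathcal V|)$ such multisets. So we can fix the $v_l$ such that all
nontrivial character averages have modulus less than $\eta$, and no nonempty sum of at most
$g^3B$ of the $v_l$ vanishes.

Let $b$ be least with $P^b\ge4M(2eg^{12})^B$, and let $\Gamma=(\mathbb F_P^b)^M$, with
positions $0,\ldots,M-1$. Then $\log|\Gamma|=O(MB\log g)$. For each $j\in J$ choose
independently a uniformly random linear map $\phi_j$ from $\mathcal V$ to the subspace of
$\Gamma$ supported on positions $j,\ldots,M-1$. Put $\Gamma_j=\phi_j(\mathcal V)$ and
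$A_j=\{\phi_j(v_1),\ldots,\phi_j(v_N)\}$.

For (i), translate the coset to $\Gamma_j$ and take the preimages $X',Y'\subseteq\mathcal V$ of
the two sets. Their densities $p_1,p_2$ are at least $\eta$. By Fourier expansion and the
Cauchy--Schwarz inequality, for uniform $v$ and $l$,
\[
\Pr[v\in X',\ v+v_l\in Y']>p_1p_2-\eta\sqrt{p_1p_2}\ge0 .
\]
So (i) holds for every choice of the maps.

For (ii), fix $i\in J$ and $1\le d\le M-i$. Consider a multiset of at most $Bd$ pairs $(j,l)$
with $i\le j<i+d$, in which the vectors $v_l$ of the pairs with $j=i$ have nonzero sum. There
are at most $(2eg^{12})^{Bd}$ such multisets. For each, the sum of the $\phi_j(v_l)$ vanishes
on positions $i,\ldots,i+d-1$ with probability $P^{-bd}$, by the randomness of $\phi_i$. Since
$M\sum_{d\ge1}(4M)^{-d}<1$, we can fix the maps so that this never happens.

Now take a vanishing sum as in (ii) with $n_i\le g^3B$. Its terms of level $i$ come from
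vectors with nonzero sum in $\mathcal V$. Its terms of level at least $i+d$ are zero on
positions $i,\ldots,i+d-1$, so the remaining terms sum to zero on those positions. Hence there
are more than $Bd$ of them. \qed

\end{document}
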